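\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Que}{Question}
\newtheorem{Thm}{Theorem}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Def}[Lm]{Definition}
\newtheorem{Prop}[Lm]{Proposition}
\newtheorem{Rem}[Lm]{Remark}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cN{{\mathcal N}}
\def\cU{{\mathcal U}}
\def\bfe{{\mathbf e}}
\def\bfr{{\mathbf r}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}

\title{Non-hyperbolic ergodic measures with a continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $r>1$ and every closed manifold of dimension $d\ge3$, we construct
a diffeomorphism with a non-atomic ergodic measure that has a continuation
to all $C^r$-close diffeomorphisms, and whose $d-2$ central Lyapunov
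exponents remain exactly zero along this continuation. The measure is a
limit of hyperbolic periodic orbits which all persist on one and the same
neighborhood, although their central exponents tend to zero. Such examples
exist arbitrarily $C^\infty$-close to the product of an Anosov automorphism
of $\TT^2$ with the identity of any closed manifold of dimension at least
two, or with a reflection of the circle.
\end{abstract}

\section{Introduction}

Can a zero Lyapunov exponent be structurally stable? For a periodic orbit
it cannot, by the Kupka--Smale theorem. On the other hand, there are open
sets of diffeomorphisms each having \emph{some} ergodic measure with a zero
exponent. Does a perturbation merely replace one such measure by another, or
can the same measure survive, together with its zero exponents? We show that
the second possibility occurs in every $C^r$ topology with $r>1$.

An ergodic measure with a vanishing Lyapunov exponent is called
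\emph{non-hyperbolic}. D\'\i az and Gorodetski \cite{DG} conjectured that,
on an open and dense subset of $\Diff^r(M)$, these measures are the only
obstruction to uniform hyperbolicity; see also \cite[Conjecture~1]{BDG}.
For $C^1$-generic diffeomorphisms they exist in every non-hyperbolic
homoclinic class \cite{DG,CCGWY}. Bonatti, D\'\i az and Gorodetski
\cite{BDG} showed that they can be supported on the whole class when the
class has a one-dimensional central bundle and saddles of both
corresponding indices.

The first open sets of systems with non-hyperbolic measures were found in
\cite{GIKN,KN}, where the measure is a limit of weaker and weaker periodic
orbits. A second method, based on blenders, was introduced in \cite{BBD2}.
These methods now give full support \cite{BBD3,BZ} and positive entropy
\cite{BDK}. Several vanishing exponents were obtained robustly for iterated
function systems in \cite{BBD1}, and generically inside homoclinic classes
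in \cite{WZ}. In all these constructions the map is given first, and then an
itinerary is selected so as to balance contraction against expansion. They
provide no relation between the measures obtained for two nearby maps. When
instead the measure is given first, the known results go in the opposite
direction: zero exponents are removed by perturbation \cite{SW,BB}.

An invariant measure on a hyperbolic set can be followed under perturbation
in the following sense.

\begin{Def}[Continuation]\label{d.cont}
Let $\mu$ be an ergodic measure of $f\in\Diff^r(M)$ and let $\cU$ be a
neighborhood of $f$. A \emph{continuation} of $\mu$ on $\cU$ consists of an
$f$-invariant Borel set $Y$ with $\mu(Y)=1$ and of injective Borel maps
$h_g\colon Y\to M$, $g\in\cU$, such that
\begin{itemize}
\item $h_f=\id$ and $h_g\circ f=g\circ h_g$;
\item $g\mapsto h_g(y)$ is continuous on $\cU$ for each $y\in Y$;
\item $h_g\to\id$ uniformly on $Y$ as $g\to f$.
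\end{itemize}
We write $\mu_g=(h_g)_*\mu$.
\end{Def}

The measures $\mu_g$ are ergodic, they depend continuously on $g$, and the
systems $(g,\mu_g)$ are all isomorphic.

\begin{Que}\label{q}
Can an ergodic measure have a continuation that consists of non-hyperbolic
measures?
\end{Que}

If only conservative perturbations are allowed, KAM tori provide examples.
For arbitrary perturbations we are not aware of any example in the
literature. Our main result is a positive answer.

\begin{Thm}\label{t.main}
Let $M$ be a closed manifold of dimension $d\ge3$ and let $1<r\le\infty$.
There are a $C^\infty$ diffeomorphism $f$ of $M$, a neighborhood $\cU$ of
$f$ in $\Diff^r(M)$, and a non-atomic ergodic measure $\mu$ of $f$ having a
continuation on $\cU$, such that the following holds for every $g\in\cU$.
\begin{enumerate}
\item The support of $\mu_g$ lies in a compact set with a partially
hyperbolic splitting $E^s\oplus E^c\oplus E^u$, where $\dim E^c=d-2$, and
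all the Lyapunov exponents of $\mu_g$ along $E^c$ are zero.
\item This set contains hyperbolic periodic orbits $O_k(g)$, $k\ge1$, each
depending continuously on $g\in\cU$, whose invariant probability measures
converge to $\mu_g$. The moduli of their central multipliers (eigenvalues
at the period) belong to a compact interval in $(0,1)$ that is independent
of $k$ and $g$.
\end{enumerate}
\end{Thm}

The phenomenon occurs next to the most classical partially hyperbolic maps.

\begin{Thm}\label{t.product}
Let $A$ be an Anosov automorphism of $\TT^2$. Let $\varrho$ be either the
identity of a closed manifold $N$ with $\dim N\ge2$, or the reflection
$x\mapsto-x$ of $N=\RR/\ZZ$. For $M=\TT^2\times N$, the diffeomorphism $f$
in Theorem~\ref{t.main} can be taken arbitrarily $C^\infty$-close to
$A\times\varrho$.
\end{Thm}

Item 2 of Theorem~\ref{t.main} says that, as in \cite{GIKN,BDG}, the
measure is a limit of periodic orbits whose central exponents tend to zero.
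The difference is that here one sequence of orbits serves all the
diffeomorphisms in $\cU$. This is impossible in the $C^1$ topology. Indeed,
by Franks' lemma \cite{F}, given any $C^1$-neighborhood of $f$, each $O_k$
with $k$ large can be made non-hyperbolic inside it. The principle that
periodic orbits which remain hyperbolic on a common neighborhood are
uniformly hyperbolic at the period is the starting point of the $C^1$
stability theory \cite{M}. It was known that Franks' lemma fails in class
$C^2$ \cite{PS}. Theorem~\ref{t.main} shows that the principle itself fails
for the family $(O_k)$, on an open set and for every $r>1$. It does so
already in dimension three, with a one-dimensional central bundle.

Let us also say what is not proved here. The conjecture of D\'\i az and
Gorodetski is not settled by these results (for recent announcements on
related $C^1$ problems see \cite{Sh,YY}; we do not use them). We control one
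measure and one sequence of periodic orbits, and not the rest of the
dynamics. In particular we do not claim that $f$ is structurally stable, nor
that $\mu_g$ has full support.

\medskip

The proof uses a fixed sequence of words over a horseshoe,
$$
W_{k+1}=\bfr_0\,W_k\,\bfr_1\,W_k\cdots\bfr_{m-1}\,W_k\,\bfr_m .
$$
For $f$, the central map along $W_k$ is the identity. For a perturbation it
has an error, and this error occurs $m$ times in $W_{k+1}$, seen in $m$
different coordinate systems. We choose these coordinates so that the affine
parts of the $m$ errors cancel, while the nonlinear parts are reduced by a
zoom. Thus the error does not grow with $k$.

Cancelling an unknown error by averaging it over a finite group is an idea
from quantum control \cite{VKL,Za}, and it is used recursively in
\cite{BG}. Conjugation by linear maps cannot cancel a scalar error, which is
precisely the error that changes the Lyapunov exponents. We cancel it by
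adding an inversion to the group. The reduction of a perturbed diffeomorphism
to a skew product follows \cite{HPS,G,IN}, and it was first used for
non-hyperbolic measures in \cite{KN}. We include a proof of the version that
we need.

In Section~\ref{s.words} we define the symbolic measure and give a
sufficient condition for it to have a lift with zero exponents.
Section~\ref{s.skew} deals with perturbations of skew products over a
horseshoe. In Section~\ref{s.main} we construct the self-correcting words
and prove Theorems~\ref{t.main} and~\ref{t.product}.

\section{Non-hyperbolic ergodic measures from nested words}\label{s.words}

Throughout the paper $c=d-2\ge1$, and $D\subset D^+$ are the closed balls of
radii $2$ and $3$ centered at the origin of $\RR^c$.

\subsection{Nested words and the adding machine}\label{ss.words}

Let $\cA$ be a finite alphabet and let $\sigma$ be the shift on
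$\Sigma=\cA^\ZZ$. We say that $\omega\in\Sigma$ \emph{begins with} a word
$w$ of length $|w|=n$ if $\omega_0\dots\omega_{n-1}=w$.

Fix $m\ge2$ and words $\bfe,\bfr_0,\dots,\bfr_m$. We assume that they are
\emph{marked}: the first letter of each of them occurs nowhere else in any
of them. Define
\begin{equation}\label{e.words}
W_0=\bfe,\qquad
W_{k+1}=\bfr_0\,W_k\,\bfr_1\,W_k\cdots\bfr_{m-1}\,W_k\,\bfr_m .
\end{equation}
The lengths $\ell_k=|W_k|$ satisfy $\ell_{k+1}=m\ell_k+\sum_j|\bfr_j|$. Hence
$\ell_k\ge2^k$, and $\ell_k/m^k$ increases to a finite limit. The copies of
$W_k$ produced by this recursion are called \emph{$k$-blocks}.

Let $\Omega$ be the space of sequences $i=(i_k)_{k\ge0}$ with
$i_k\in\{1,\dots,m\}$, endowed with the uniform product measure. Given
$i\in\Omega$, write a $0$-block starting at position $0$. Then, inductively,
regard the $k$-block already written as the $i_k$-th copy of $W_k$ in a
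$(k+1)$-block. These nested blocks exhaust $\ZZ$ and define a sequence
$\omega(i)\in\Sigma$, which depends continuously on $i$. We call them the
blocks \emph{of $i$}, and denote by $-t_k(i)$ the position where the
$k$-block of $i$ starts.

Let $\Omega_*\subset\Omega$ be the full measure set of sequences that are
neither eventually equal to $1$ nor eventually equal to $m$. For
$i\in\Omega_*$, let $k$ be the first index with $i_k\ne m$, and put
$$
i^+=(\underbrace{1,\dots,1}_{k},i_k+1,i_{k+1},\dots),\qquad
\tau(i)=|\bfe|+k|\bfr_m|+|\bfr_{i_k}|+k|\bfr_0| .
$$
The map $i\mapsto i^+$ is the adding machine, an ergodic bijection of
$\Omega_*$. The next $0$-block in $\omega(i)$ starts at position $\tau(i)$,
and $\sigma^{\tau(i)}\omega(i)=\omega(i^+)$.

\begin{Lm}\label{l.nu}
The map $(i,t)\mapsto\sigma^t\omega(i)$, where $i\in\Omega_*$ and
$0\le t<\tau(i)$, is injective. Its image $X$ is a $\sigma$-invariant Borel
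set. The normalized image $\nu$ of the product of the uniform measure and
the counting measure is a non-atomic ergodic probability.
\end{Lm}

\begin{proof}
Since the words are marked, a sequence $\sigma^t\omega(i)$ splits in a
unique way into words $\bfe$ and $\bfr_j$. The last copy of $\bfe$ starting
at a position $\le0$ determines $t$ and the $0$-block of $i$. Once the
$k$-block of $i$ is known, the word following it is $\bfr_{i_k}$. This
determines $i_k$ and the $(k+1)$-block. So the map is injective, and
$(X,\sigma)$ is the tower of height $\tau$ over the adding machine. The
function $\tau$ is integrable because $\sum_k k\,m^{-k}<\infty$, and the
remaining assertions follow.
\end{proof}

\subsection{A sufficient condition for the vanishing of the exponents}

Let $(g_\omega)_{\omega\in\Sigma}$ be a family of $C^1$ diffeomorphisms of
$\RR^c$, continuous in $\omega$ for the $C^1$ topology, with
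$Dg_\omega^{\pm1}$ uniformly bounded. Denote the iterates of the associated
skew product by $(\omega,x)\mapsto(\sigma^n\omega,g^n_\omega(x))$,
$n\in\ZZ$.

\begin{Def}[Entrance maps]
Suppose that $\omega$ begins with $W_{k+1}$ and that the $j$-th copy of
$W_k$ in \eqref{e.words} starts at position $t$. Then $g^t_\omega$ is called
an \emph{entrance map} of level $k$ and type $j$.
\end{Def}

\begin{Prop}\label{p.criterion}
Assume that there is $\kappa>0$ such that every entrance map $H$, of every
level, satisfies
\begin{equation}\label{e.entrance}
H(D)\subset D,\qquad
\kappa|v|\le|DH(x)v|\le\tfrac12|v|\quad(x\in D,\ v\in\RR^c).
\end{equation}
Then there is a Borel map $x\colon X\to\RR^c$ with
$x(\sigma\omega)=g_\omega(x(\omega))$, such that all the fiber Lyapunov
exponents of the lift of $\nu$ to the graph of $x$ are zero.
\end{Prop}

\begin{proof}
Fix $i\in\Omega$. Let $H_k$ be the composition of the fiber maps along
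$\omega(i)$ from time $-t_{k+1}(i)$ to time $-t_k(i)$. This is an entrance
map of level $k$ and type $i_k$. By \eqref{e.entrance}, the formula
\begin{equation}\label{e.xk}
\{x_k(i)\}=\bigcap_{n>k}H_k\circ H_{k+1}\circ\dots\circ H_{n-1}(D)
\end{equation}
defines a point $x_k(i)\in D$, and $x_k(i)=H_k(x_{k+1}(i))$. The $n$-th set
in \eqref{e.xk} has diameter at most $4\cdot2^{k-n}$, so $x_k$ is continuous
in $i$.

If $i\in\Omega_*$, the $k$-blocks of $i$ and $i^+$ coincide for large $k$,
up to the shift by $\tau(i)$. Hence
$x_0(i^+)=g^{\tau(i)}_{\omega(i)}(x_0(i))$, and
$x(\sigma^t\omega(i))=g^t_{\omega(i)}(x_0(i))$ defines an invariant graph.

The map $g_{\omega(i)}^{-t_k(i)}$ is the inverse of
$H_0\circ\dots\circ H_{k-1}$. So for every unit vector $v$,
$$
0\le\log\big|Dg_{\omega(i)}^{-t_k(i)}(x_0(i))\,v\big|\le k\log(1/\kappa).
$$
If $i_{k-1}\ne1$, then $t_k(i)\ge\ell_{k-1}\ge2^{k-1}$. For $i\in\Omega_*$
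this happens for infinitely many $k$. By the Oseledets theorem all the
exponents are zero.
\end{proof}

The entrance maps of level $k$ and type $j\ge2$ are compositions of at least
$2^k$ fiber maps. The point of the construction will be that
\eqref{e.entrance} can nevertheless hold at all levels on an open set of
systems.

\section{Skew products over horseshoes and their perturbations}\label{s.skew}

Fix $0<\alpha<\min\{1,r-1\}$ and put
$$
\beta=\frac\alpha2,\qquad \vartheta=\frac{\alpha-\beta}{1+\alpha}.
$$
We use the norms $\|u\|_{1+\alpha}=\|u\|_0+\|Du\|_0+[Du]_\alpha$, where
$\|\cdot\|_0$ is the supremum norm and $[\,\cdot\,]_\alpha$ is the H\"older
seminorm, and similarly for $\beta$. The domain is the whole space unless it
is indicated. We recall the interpolation inequality
\begin{equation}\label{e.interp}
\|u\|_{1+\beta}\le C\,\|u\|_0^{\vartheta}\,\|u\|_{1+\alpha}^{1-\vartheta}.
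\end{equation}
We also use two standard facts about composition in these norms. Composition
on the right with a map whose derivative is bounded in the H\"older norm is
a bounded linear operator. Composition on the left with a $C^\infty$ map
with bounded derivatives is a smooth operator, so Taylor's formula applies
to it. In particular, the composition of two maps that are $\eps$-close to
two such $C^\infty$ maps is $C\eps$-close to the composition of the latter.

\subsection{The model and its central manifolds}

For $c\ge2$, let $\cD$ be the identity component of the group of compactly
supported $C^\infty$ diffeomorphisms of $\RR^c$. For $c=1$, let $\cD$ be the
group of $C^\infty$ diffeomorphisms of $\RR$ that coincide with $\id$ or
with $-\id$ outside a compact set.

Take maps $f_a\in\cD$, $a\in\cA$. For a word $w=a_1\dots a_n$ put
$f_w=f_{a_n}\circ\dots\circ f_{a_1}$. Choose $b\ge3$ such that each $f_a$
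equals $\pm\id$ outside the closed ball $\bar B(0,b)$, which is therefore
invariant. Choose $L\ge2$ such that
\begin{equation}\label{e.L}
\|D\varphi^{\pm1}\|_0+[D\varphi^{\pm1}]_\alpha\le L
\end{equation}
for every $\varphi$ sufficiently $C^{1+\alpha}$-close to one of the $f_a$.
The number $L$ depends only on bounds for the first two derivatives of the
$f_a^{\pm1}$. Note that \eqref{e.L} gives
$\|u\circ\varphi^{\pm1}\|_{1+\alpha}\le L^2\|u\|_{1+\alpha}$. Let
$\lambda>0$ satisfy
\begin{equation}\label{e.lambda}
L^4(2\lambda)^\vartheta\le\tfrac12 .
\end{equation}

Take numbers $s_a,u_a$ such that the intervals $[s_a-\lambda,s_a+\lambda]$
are pairwise disjoint and contained in $(-1,1)$, and likewise for the
intervals $[u_a-\lambda,u_a+\lambda]$. On $\RR^d=\RR\times\RR^c\times\RR$
define
\begin{gather*}
F_a(s,x,u)=\big(s_a+\lambda_a s,\ f_a(x),\ (u-u_a)/\lambda_a'\big),
\qquad \lambda_a,\lambda_a'\in\{\lambda,-\lambda\},\\
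B_a=[-1,1]\times\bar B(0,b+1)\times[u_a-\lambda,u_a+\lambda].
\end{gather*}

\begin{Def}
A $C^\infty$ diffeomorphism $F$ of $M$ \emph{contains the model}
$(f_a)_{a\in\cA}$ if, in some chart, it coincides with $F_a$ on a
neighborhood of $B_a$ for every $a$, and \eqref{e.lambda} holds.
\end{Def}

Let $g$ be $C^r$-close to such an $F$. Multiplying $g-F_a$ by a fixed cutoff
function, we obtain maps $G_a=F_a+p_a$ of $\RR^d$ which coincide with $g$
near $B_a$. Write $p_a=(p_a^s,p_a^c,p_a^u)$ and
$$
\eps=\max_a\|p_a\|_{1+\alpha}.
$$
Then $\eps\to0$ as $g\to F$. In this section $C$ denotes constants that
depend on the model but not on $g$.

\begin{Lm}[Central manifolds]\label{l.center}
If $\eps$ is small, there are functions
$\gamma^s_\omega,\gamma^u_\omega\colon\RR^c\to\RR$, $\omega\in\Sigma$, of
$C^{1+\alpha}$ norm at most $2$, and diffeomorphisms $g_\omega$ of $\RR^c$,
such that the maps
$\Gamma_\omega(x)=(\gamma^s_\omega(x),x,\gamma^u_\omega(x))$ satisfy
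$$
G_{\omega_0}\circ\Gamma_\omega=\Gamma_{\sigma\omega}\circ g_\omega .
$$
Moreover:
\begin{enumerate}
\item $\|g_\omega-f_{\omega_0}\|_{1+\alpha}\le C\eps$.
\item If $\omega_j=\omega'_j$ for $|j|\le n$, then
$$
\|\Gamma_\omega-\Gamma_{\omega'}\|_0\le C(2\lambda)^n,\qquad
\|g_\omega-g_{\omega'}\|_0\le C\eps(2\lambda)^n .
$$
\item In the supremum norm, $\Gamma_\omega$ and $g_\omega$ are Lipschitz
functions of $(p_a)$, uniformly in $\omega$. If $|x|\le b+1$, then
$\Gamma_\omega(x)\in B_{\omega_0}$.
\end{enumerate}
\end{Lm}

\begin{proof}
The families $\gamma=(\gamma^s_\omega,\gamma^u_\omega)_{\omega\in\Sigma}$ of
functions with $C^{1+\alpha}$ norm at most $2$ form a complete metric space
for the supremum distance. Given such a family, write $a=\omega_0$ and put
$$
g_\omega=f_a+p^c_a\circ\Gamma_\omega .
$$
This map satisfies item~1, so it is a diffeomorphism satisfying \eqref{e.L}.
Define a new family $\mathcal T\gamma$ by
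\begin{align*}
(\mathcal T\gamma)^s_{\sigma\omega}
 &=\big(s_a+\lambda_a\gamma^s_\omega+p^s_a\circ\Gamma_\omega\big)\circ g_\omega^{-1},\\
(\mathcal T\gamma)^u_{\omega}
 &=u_a+\lambda_a'\big(\gamma^u_{\sigma\omega}\circ g_\omega-p^u_a\circ\Gamma_\omega\big).
\end{align*}
The invariance equation is equivalent to $\mathcal T\gamma=\gamma$. The new
functions have $C^{1+\alpha}$ norm at most $1+L^2(2\lambda+C\eps)\le2$. If
$\gamma$ changes by $\Delta$ in the supremum distance, then
$g_\omega^{\pm1}$ changes by at most $C\eps\Delta$, and $\mathcal T\gamma$
by at most $(\lambda+C\eps)\Delta\le2\lambda\Delta$. So $\mathcal T$ has a
unique fixed point $\gamma$.

By induction, $(\mathcal T^n0)_\omega$ depends only on
$\omega_{-n},\dots,\omega_n$. Its distance to $\gamma_\omega$ is at most
$2(2\lambda)^n$. This gives the first estimate in item~2, and the second
follows from the formula for $g_\omega$.

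The contraction $\mathcal T$ is Lipschitz in $(p_a)$ for the supremum norms,
and hence so is its fixed point. For $\eps=0$ the functions
$\gamma^s_\omega,\gamma^u_\omega$ are constant. They are the coordinates of
the point with itinerary $\omega$ of an affine horseshoe, and this horseshoe
is a compact subset of the interior of the rectangles
$[-1,1]\times[u_a-\lambda,u_a+\lambda]$. Item~3 follows.
\end{proof}

\begin{Rem}\label{r.ph}
{\rm For $g$ close to $F$, the maximal invariant set in $\bigcup_aB_a$ is
partially hyperbolic by the cone criterion. Its strong bundles are lines,
with rates close to $\lambda$ and $\lambda^{-1}$. Vectors tangent to the
graphs $\Gamma_\omega$ have rates between $L^{-1}$ and $L$ in both time
directions. So along a $g$-orbit that stays in these graphs and in the
boxes, the graphs are tangent to $E^c$, and the central Lyapunov exponents
are the fiber exponents of $(g_\omega)$. By item~2 and \eqref{e.interp},
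$\omega\mapsto g_\omega$ is continuous in the $C^1$ topology.}
\end{Rem}

\subsection{Two occurrences of the same word}

The map $g_\omega$ depends on the whole sequence $\omega$, so two
occurrences of a word give different fiber maps. The next lemma moves this
difference to the two ends of the word. It is essential that the bound does
not depend on the length.

\begin{Lm}\label{l.context}
If $\omega$ and $\omega'$ begin with the same word of length $n$, then
$$
g^n_{\omega'}=\psi^+\circ g^n_\omega\circ\psi^- ,
$$
where $\psi^\pm$ are diffeomorphisms with
$\|\psi^\pm-\id\|_{1+\beta}\le C\eps^\vartheta$, and $C$ is independent of
$n$.
\end{Lm}

\begin{proof}
Put $l=\lfloor n/2\rfloor$ and
$$
\psi^-_j=(g^j_\omega)^{-1}\circ g^j_{\omega'},\qquad
\psi^+_j=g^j_{\sigma^{n-j}\omega'}\circ(g^j_{\sigma^{n-j}\omega})^{-1}.
$$
The identity holds with $\psi^-=\psi^-_l$ and $\psi^+=\psi^+_{n-l}$. We have
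$\psi_0^\pm=\id$.

For $j<l$, the sequences $\sigma^j\omega$ and $\sigma^j\omega'$ agree on
$[-j,j]$. For $j<n-l$, the same is true of $\sigma^{n-j-1}\omega$ and
$\sigma^{n-j-1}\omega'$. In these respective ranges
Lemma~\ref{l.center} gives
$$
\|\psi^\pm_{j+1}-\psi^\pm_j\|_0\le C\eps\,L^{j}(2\lambda)^j .
$$
By induction, a composition of $k$ maps satisfying \eqref{e.L} has
derivative bounded by $L^k$, with $\alpha$-H\"older seminorm bounded by
$L^{2k}$. As $\psi_j^\pm$ has $2j$ factors,
$$
\|\psi^\pm_{j+1}-\psi^\pm_j\|_{1+\alpha}\le CL^{4j}.
$$
By \eqref{e.interp} and \eqref{e.lambda},
$$
\|\psi^\pm_{j+1}-\psi^\pm_j\|_{1+\beta}
\le C\eps^\vartheta\big(L^4(2\lambda)^\vartheta\big)^j
\le C\eps^\vartheta2^{-j}.
$$
Summing over $j$ proves the lemma.
\end{proof}

\section{Main construction: self-correcting words}\label{s.main}

\subsection{Cancellation of affine errors}

For a local diffeomorphism $S$ and a vector field $v$, let
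$S^*v=(DS)^{-1}\,v\circ S$ be the pullback. If $c=1$, let $G=\{\pm1\}$ and
$\iota(x)=1/x$. If $c\ge2$, let $G$ be the group of signed permutation
matrices of determinant one, and
$$
\iota(x)=\frac{(x_1,\dots,x_{c-1},-x_c)}{|x|^2}.
$$
Let $S_1=\id,S_2,\dots,S_m$, with $m=2\,\#G$, be the maps $U$ and
$U\circ\iota$, $U\in G$. They are diffeomorphisms of $\RR^c\setminus\{0\}$,
and they preserve orientation when $c\ge2$. For $c=1$ they are $\pm x$ and
$\pm1/x$.

\begin{Lm}\label{l.cancel}
For every affine vector field $v$ we have $\sum_{j=1}^mS_j^*v=0$ on
$\RR^c\setminus\{0\}$.
\end{Lm}

\begin{proof}
The sum equals $\bar v+\iota^*\bar v$, where $\bar v=\sum_{U\in G}U^*v$ is
an affine $G$-invariant field. Since $G$ fixes no non-zero vector,
$\bar v(x)=Bx$ for a matrix $B$ commuting with $G$.

If $c=1$, then $B$ is a real scalar. This is also true if $c\ge3$: commuting
with the sign changes of pairs of coordinates makes $B$ diagonal, and
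commuting with the signed transpositions makes its entries equal. If $c=2$,
then $B$ is the multiplication by a complex number and $\iota(z)=1/z$. In
all cases $\iota(e^{tB}x)=e^{-tB}\iota(x)$, so $\iota^*\bar v=-\bar v$.
\end{proof}

Fix a unit vector $e\in\RR^c$ and put $V=\bar B(e,1/4)$. Each $S_j$ maps $V$
into $\bar B(0,4/3)$. Choose $C_0\ge1$ such that, for all $j$ and all vector
fields $v$,
$$
\|DS_j\|_{0,V}\le C_0,\qquad
\|S_j^*v\|_{1+\beta,V}\le C_0\|v\|_{1+\beta,D}.
$$
Fix $\theta>0$ with
\begin{equation}\label{e.theta}
14\,m\,C_0\,\theta^\beta\le\tfrac12 ,
\end{equation}
and let $q(x)=e+\theta x$. Then $q(D^+)\subset V$ and $C_0\theta\le1/4$.

Each embedding $S_j\circ q\colon D^+\to\RR^c$ extends to a map $T_j\in\cD$.
This is clear for $c=1$, and for $c\ge2$ it is the disc theorem \cite{Pa}.
We have
\begin{equation}\label{e.T}
T_j(D^+)\subset\bar B(0,4/3),\qquad \|DT_j\|_{0,D^+}\le\tfrac14 .
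\end{equation}
On $D^+$ we have $T_j^*v=q^*(S_j^*v)$, and $D(q^*u)=Du\circ q$ for every
field $u$. Together with Lemma~\ref{l.cancel}, this gives the two properties
on which the construction rests:
\begin{gather}
\sum_{j=1}^mT_j^*v=0\ \text{ on $D^+$, for every affine field }v;\label{e.cancel}\\
[D(T_j^*v)]_{\beta,D^+}\le C_0\,\theta^\beta\,\|v\|_{1+\beta,D}
\ \text{ for every field }v.\label{e.zoom}
\end{gather}
Finally, put $T_0=T_{m+1}=\id$ and
$$
R_j=T_{j+1}\circ T_j^{-1}\in\cD,\qquad j=0,\dots,m .
$$

\subsection{A trapping region for the errors}

For $\eta\in(0,1]$ and $\delta>0$, let $\cN(\eta,\delta)$ be the set of maps
$\Phi\colon\RR^c\to\RR^c$ which on $D$ can be written as
$$
\Phi=\id+v+w,\qquad v\text{ affine},\quad
\|v\|_{1+\beta,D}\le\delta,\quad \|w\|_{1+\beta,D}\le\eta\delta .
$$

\begin{Prop}\label{p.trap}
There are $\eta\in(0,1]$, $\delta_0>0$ and $C_1>0$ such that the following
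holds for $0<\delta\le\delta_0$. Let $\Phi\in\cN(\eta,\delta)$, and let
$\widetilde R_0,\dots,\widetilde R_m$ satisfy
$\|\widetilde R_j-R_j\|_{1+\beta}\le\delta^2$. Then
$$
\Phi'=\widetilde R_m\circ\Phi\circ\widetilde R_{m-1}\circ\dots\circ
\widetilde R_1\circ\Phi\circ\widetilde R_0\ \in\ \cN(\eta,\delta).
$$
Moreover, for $1\le j\le m$, the partial composition
$\widetilde R_{j-1}\circ\Phi\circ\dots\circ\Phi\circ\widetilde R_0$ is
$C_1\delta$-close to $T_j$ in $C^1(D)$.
\end{Prop}

\begin{proof}
In this proof $O(\cdot)$ refers to $C^{1+\beta}$ norms. The implied
constants depend on the maps $T_j$ but not on $\eta$ or $\delta$. Put
$$
E_j=T_{j+1}^{-1}\circ\widetilde R_j\circ T_j,\qquad
\Psi_j=T_j^{-1}\circ\Phi\circ T_j ,
$$
so that
\begin{equation}\label{e.factor}
\Phi'=E_m\circ\Psi_m\circ\dots\circ E_1\circ\Psi_1\circ E_0 .
\end{equation}
Write $\Phi=\id+v+w$ as in the definition of $\cN(\eta,\delta)$. Since
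$T_j(D^+)\subset D$ for $1\le j\le m$, Taylor's formula for the smooth maps
$T_j^{-1}$ gives, on $D^+$,
$$
E_j=\id+O(\delta^2),\qquad
\Psi_j=\id+T_j^*v+T_j^*w+O(\delta^2).
$$
In particular, every factor in \eqref{e.factor} is $\id+O(\delta)$ on $D^+$.
For small $\delta$, the successive partial compositions in \eqref{e.factor}
therefore map $D$ into $D^+$ and are $\id+O(\delta)$ on $D$. Let $Z_j$ be
the composition of the factors preceding $\Psi_j$. The partial composition
in the statement equals $T_j\circ Z_j$, which proves the last assertion.

Adding the displacements produced by the successive factors, we get on $D$
$$
\Phi'-\id=\sum_{j=1}^m(T_j^*v)\circ Z_j+\sum_{j=1}^m(T_j^*w)\circ Z_j+O(\delta^2).
$$
As $v$ is affine, $T_j^*v$ has $C^3$ norm $O(\delta)$ on $D^+$. Hence
$(T_j^*v)\circ Z_j=T_j^*v+O(\delta^2)$, and by \eqref{e.cancel} the first
sum is $O(\delta^2)$. Thus
\begin{equation}\label{e.rest}
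\Phi'-\id=\sum_{j=1}^m(T_j^*w)\circ Z_j+O(\delta^2).
\end{equation}

Let $v'$ be the Taylor polynomial of degree one of $\Phi'-\id$ at the
origin, and let $w'=\Phi'-\id-v'$. By \eqref{e.rest},
$$
\|v'\|_{1+\beta,D}\le C_2\,\eta\delta+O(\delta^2),
$$
where $C_2\ge1$ depends only on the $T_j$. Fix $\eta=1/(2C_2)$.

To estimate $w'$, use the chain rule and \eqref{e.zoom}:
\begin{align*}
[D((T_j^*w)\circ Z_j)]_{\beta,D}
&\le[D(T_j^*w)]_{\beta,D^+}\,\|DZ_j\|_{0,D}^{1+\beta}
 +\|D(T_j^*w)\|_{0,D^+}\,[DZ_j]_{\beta,D}\\
&\le2C_0\theta^\beta\eta\delta+O(\delta^2).
\end{align*}
The map $w'$ vanishes at the origin together with its derivative, and $D$
has radius $2$. Hence $\|w'\|_{1+\beta,D}\le7[Dw']_{\beta,D}$. By
\eqref{e.rest} and \eqref{e.theta},
$$
\|w'\|_{1+\beta,D}\le14\,mC_0\theta^\beta\eta\delta+O(\delta^2)
\le\tfrac12\eta\delta+O(\delta^2).
$$
For small $\delta$ we conclude that $\|v'\|_{1+\beta,D}\le\delta$ and
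$\|w'\|_{1+\beta,D}\le\eta\delta$.
\end{proof}

\begin{Rem}
{\rm The factor $\theta^\beta$ in \eqref{e.zoom} is the reason for the
hypothesis $r>1$. For $c=1$, identity \eqref{e.cancel} applied to a constant
field shows that the $T_j$ cannot all preserve orientation. This explains
the reflection in Theorem~\ref{t.product}.}
\end{Rem}

\subsection{The measure and its continuation}

The following local statement contains the dynamical part of
Theorems~\ref{t.main} and~\ref{t.product}.

\begin{Thm}\label{t.local}
Suppose that $F$ contains a model $(f_a)_{a\in\cA}$ for which there are
marked words $\bfe,\bfr_0,\dots,\bfr_m$ with
$$
f_\bfe=\id,\qquad f_{\bfr_j}=R_j\quad(j=0,\dots,m).
$$
Then the conclusions of Theorem~\ref{t.main} hold with $f=F$.
\end{Thm}

\begin{proof}
Define $W_k$, $X$ and $\nu$ as in Section~\ref{ss.words}. They do not depend
on the perturbation. Let $\delta\le\delta_0$ be small, and let $g$ be so
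close to $F$ that $\eps^\vartheta$ is much smaller than $\delta^2$. The
constants $C$ below do not depend on $g$, $\delta$ or $k$.

\medskip\noindent
\emph{Step 1: the errors do not accumulate.} We claim that for all $k\ge0$:
\begin{description}
\item[(a)] if $\omega$ begins with $W_k$, then
$g_\omega^{\ell_k}\in\cN(\eta,\delta)$;
\item[(b)] every entrance map of level $k$ and type $j$ is $C\delta$-close
to $T_j$ in $C^1(D)$.
\end{description}
By Lemma~\ref{l.center}, the fiber map along any occurrence of $\bfe$ is
$C\eps$-close to $\id$ in the $C^{1+\beta}$ norm, and the fiber map along
any occurrence of $\bfr_j$ is $C\eps$-close to $R_j$. This gives (a) for
$k=0$.

Assume (a) for $k$, and let $\omega$ begin with $W_{k+1}$. Let
$\Phi\in\cN(\eta,\delta)$ be the fiber map along the first copy of $W_k$. By
Lemma~\ref{l.context}, the fiber map along the $j$-th copy is
$\chi_j^+\circ\Phi\circ\chi_j^-$, where
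$\|\chi^\pm_j-\id\|_{1+\beta}\le C\eps^\vartheta$. Put
$\chi_0^+=\chi^-_{m+1}=\id$, let $R_j'$ be the fiber map along $\bfr_j$ in
\eqref{e.words}, and set
$$
\widetilde R_j=\chi^-_{j+1}\circ R_j'\circ\chi^+_j .
$$
Then $\|\widetilde R_j-R_j\|_{1+\beta}\le C\eps^\vartheta\le\delta^2$, with
$C$ independent of $k$, and
$$
g_\omega^{\ell_{k+1}}=\widetilde R_m\circ\Phi\circ\dots\circ
\widetilde R_1\circ\Phi\circ\widetilde R_0 .
$$
Proposition~\ref{p.trap} gives (a) for $k+1$. The entrance map of type $j$
is the $j$-th partial composition in that proposition, followed by
$(\chi_j^-)^{-1}$. This gives (b) for $k$ and completes the induction.

\medskip\noindent
\emph{Step 2: the invariant graph.} By (b) and \eqref{e.T}, condition
\eqref{e.entrance} holds if $\delta$ is small. Let $x^g\colon X\to\RR^c$ be
given by Proposition~\ref{p.criterion}. We claim that
\begin{equation}\label{e.close}
\sup_X|x^g-x^F|\le C\delta .
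\end{equation}
For $F$, the fiber map along every block is the identity, and the entrance
maps are exactly the $T_j$. By (b) and \eqref{e.xk}, the points $x_k(i)$ for
$g$ and for $F$ differ by at most $C\delta\sum_{n\ge0}2^{-n}$. So
\eqref{e.close} holds at the start of every block. By (a), it also holds at
the end of every block. Every word $\bfe$ or $\bfr_j$ in the decomposition
of a sequence of $X$ starts at the start or at the end of a block. These
words have bounded length, so \eqref{e.close} holds at all times.

The values of $x^F$ lie in the invariant ball $\bar B(0,b)$, hence
$|x^g|\le b+1$. By Lemma~\ref{l.center}, the point
$$
z_g(\omega)=\Gamma_\omega(x^g(\omega)),\qquad\omega\in X,
$$
belongs to $B_{\omega_0}$, where $G_{\omega_0}=g$. Therefore
$g\circ z_g=z_g\circ\sigma$. The Borel map $z_g$ is injective because the
boxes $B_a$ are disjoint.

\medskip\noindent
\emph{Step 3: continuation and exponents.} Fix one small $\delta$, and let
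$\cU$ be a neighborhood of $F$ on which the preceding steps apply. Put
$$
Y=z_F(X),\qquad \mu=(z_F)_*\nu,\qquad h_g=z_g\circ z_F^{-1}.
$$
By Lemma~\ref{l.nu}, $\mu$ is ergodic and non-atomic. Each finite
composition in \eqref{e.xk} depends continuously on $g$, and the diameters
of the images tend to zero uniformly in $g$. Hence $g\mapsto h_g(y)$ is
continuous for each $y$. As $g\to F$, Steps~1 and~2 apply with arbitrarily
small $\delta$, while the definition of $x^g$ does not involve $\delta$. So
\eqref{e.close} and item~3 of Lemma~\ref{l.center} show that $h_g\to\id$
uniformly. Thus $(h_g)$ is a continuation of $\mu$.

By Proposition~\ref{p.criterion} and Remark~\ref{r.ph}, all the central
exponents of $\mu_g=(z_g)_*\nu$ vanish. This proves item~1 of
Theorem~\ref{t.main}.

\medskip\noindent
\emph{Step 4: the periodic orbits.} For $k\ge1$, consider the periodic
sequence obtained by repeating the word $W_k\bfr_0$. Its least period is
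$\ell_k+|\bfr_0|$, since a run of $k+1$ consecutive words $\bfr_0$ occurs
exactly once in each repetition. By (a), the fiber map along one period is
$C\delta$-close in $C^1(D)$ to $R_0=T_1$, which equals $q$ on $D^+$. If
$\delta$ was chosen small, this map is a contraction of $D$. It has a unique
fixed point in $D$, depending continuously on $g$, whose multipliers have
moduli in $[\theta/2,2\theta]\subset(0,1)$. As in Step~2, the corresponding
orbit stays in the boxes. It is a hyperbolic periodic orbit $O_k(g)$ of $g$.

It remains to prove the convergence. Fix $j$. The $j$-blocks of $O_k(g)$ are
indexed by their addresses $(i_j,\dots,i_{k-1})$ in $W_k$, and each address
occurs once. Compare such a block with the $j$-block of a sequence
$i\in\Omega_*$ having the same digits $i_j,\dots,i_{2n-1}$, where $j<n$ and
$2n\le k$. The two itineraries agree on the surrounding $n$-block and on at
least $n$ further letters on each side. Both starting points have fiber
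coordinate in a set $H_j\circ\dots\circ H_{n-1}(D)$ as in \eqref{e.xk}. Let
$j<l\le n$. Each of these sets is contained in the corresponding set
$H_j\circ\dots\circ H_{l-1}(D)$, which has diameter at most $4\cdot2^{j-l}$.
For fixed $l$, item~2 of Lemma~\ref{l.center} shows that the two
compositions $H_j\circ\dots\circ H_{l-1}$ become uniformly close as
$n\to\infty$. Hence the distance in $M$ between the two starting points
tends to zero as $n\to\infty$, uniformly in $k$ and in the addresses.

Consequently, as $k\to\infty$, the distribution of the part of $O_k(g)$
lying in $j$-blocks converges to the normalized restriction of $\mu_g$ to
$j$-blocks. The proportion of time spent in $j$-blocks tends to
$$
\frac{\ell_j/m^j}{\lim_{k}\ell_k/m^k},
$$
which is also the $\nu$-measure of the set of sequences whose position $0$
lies in a $j$-block. This number tends to $1$ as $j\to\infty$. So the
periodic measures converge to $\mu_g$.
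\end{proof}

\subsection{Realization of the models}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\cA$ consist of $m+2$ letters $\bfe,\bfr_0,\dots,\bfr_m$, with
$f_\bfe=\id$ and $f_{\bfr_j}=R_j$. Regarded as words of length one, they are
marked. Choose $\lambda$ small, and choose the signs of the $\lambda_a$ so
that every $F_a$ preserves orientation. The boxes $B_a$ are contained in the
interiors of pairwise disjoint smooth closed balls, whose images under the
respective $F_a$ are also pairwise disjoint. By the disc theorem \cite{Pa},
these embeddings extend to one compactly supported diffeomorphism of
$\RR^d$. Transport it to $M$ by a chart and extend it by the identity. The
resulting diffeomorphism contains the model, and Theorem~\ref{t.local}
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.product}]
Identify an open subset of $N$ with $\RR^c$, in such a way that
$\varrho=-\id$ there if $c=1$.

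\medskip\noindent
\emph{The letters.} The identity component of the group of compactly
supported $C^\infty$ diffeomorphisms of $\RR^c$ is simple \cite{Th,Ba}. The
time-one maps of compactly supported vector fields generate a non-trivial
normal subgroup, so they generate the whole group. Hence each $R_j$ is a
finite composition of such maps, followed by $\varrho$ if $R_j$ reverses
orientation.

Let $\cA$ contain one letter $a$ for each vector field $\xi_a$ used in these
compositions. Add a letter $o$, and one marker letter for each of the $m+2$
words to be defined. For these additional letters put $\xi_a=0$. Denote by
$\varphi_a^t$ the flow of $\xi_a$. For a positive integer $l$, set
$$
f_a=\varrho\circ\varphi_a^{1/l}.
$$
The word $(ao)^l$ has fiber map $\varphi^1_a$, the word $o$ has fiber map
$\varrho$, and a marker followed by $o$ has fiber map $\id$. So there are
marked words with $f_\bfe=\id$ and $f_{\bfr_j}=R_j$. Neither the alphabet
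nor the constant $L$ depends on $l$.

\medskip\noindent
\emph{The diffeomorphism.} Choose points $y_a\in\TT^2$, $a\in\cA$, which are
homoclinic to the fixed point $0$ and lie on distinct orbits. Choose
disjoint closed discs $V_a$ centered at the $y_a$ that contain no other
point of the closure of these orbits. Let $\zeta_a$ be a bump function
supported in $V_a$ and equal to $1$ near $y_a$. Define
$$
f(y,x)=\big(Ay,\ \varrho\circ\varphi_a^{\zeta_a(y)/l}(x)\big)
\quad\text{for }y\in V_a,
$$
and $f=A\times\varrho$ elsewhere. As $l\to\infty$, this diffeomorphism tends
to $A\times\varrho$ in the $C^\infty$ topology. In particular, it is
partially hyperbolic on $M$ for large $l$.

Let $\lambda_0<1$ be the modulus of the contracting eigenvalue of $A$, and
use linear coordinates $(s,u)$ near $0$ along the eigendirections. Take a
large even integer $k$, and put $n=2k+1$ and $\lambda=\lambda_0^n$. Rescale
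the coordinates by taking $K\lambda_0^k$ as unit of length, where $K$ is a
large constant. Then $A^{-k}y_a=(0,u_a)$ and $A^{k+1}y_a=(s_a,0)$, where the
$u_a$, and likewise the $s_a$, are distinct points of $(-1,1)$ that do not
depend on $k$.

Near the rectangle $[-1,1]\times[u_a-\lambda,u_a+\lambda]$ we have
$$
A^n(s,u)=\big(s_a\pm\lambda s,\ \pm(u-u_a)/\lambda\big).
$$
For $0\le j\le n$, the $j$-th iterate of this rectangle is
$O(\lambda_0^k)$-close to $A^{j-k}y_a$. So for large $k$ it meets the union
of the discs only when $j=k$, and at that time it lies in the region where
$\zeta_a=1$. Since $k$ is even, the fiber map of $f^n$ over the rectangle is
$\varrho^{k+1}\circ\varphi_a^{1/l}\circ\varrho^k=f_a$. For large $k$,
condition \eqref{e.lambda} also holds. Thus $F=f^n$ contains the model.

\medskip\noindent
\emph{From $f^n$ to $f$.} Theorem~\ref{t.local} gives a measure $\mu$ of
$F$, a set $Y$, and maps $h_{g^n}$ for $g$ close to $f$. The $g$-orbit of a
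point of $h_{g^n}(Y)$ visits $\bigcup_aV_a\times N$ exactly at the times
congruent to $k$ modulo $n$. So the sets $g^j(h_{g^n}(Y))$, $0\le j<n$, are
pairwise disjoint. The maps
$$
f^j(y)\mapsto g^j(h_{g^n}(y)),\qquad y\in Y,\quad 0\le j<n,
$$
therefore form a continuation of the $f$-ergodic measure
$\frac1n\sum_{j<n}f^j_*\mu$. Its central exponents vanish for every $g$. The
$g$-orbits containing the periodic orbits $O_k(g^n)$ of
Theorem~\ref{t.local} have the same multipliers as those orbits, and they
satisfy item~2 of Theorem~\ref{t.main}.
\end{proof}

\end{document}
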